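# The Levi problem in non-archimedean geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Levi problem over every complete non-archimedean field. An open subset of a smooth Stein space is Stein if it is locally Stein, if it is the union of an increasing sequence of Stein open sets, or if it has a plurisubharmonic exhaustion function. For compact holomorphically separable spaces, with arbitrary singularities and boundary, we show that being Stein is a local property. We also prove Temkin's conjecture characterizing the affinoids among compact Stein spaces, without its hypothesis on the ground field.

## 1. Introduction

Let $k$ be a complete non-archimedean field, possibly trivially valued. A *space* is a separated $k$-analytic space in the sense of [Ber93], and cohomology is taken in the G-topology. A space is *good* if every point has an affinoid neighbourhood. Smooth spaces have no boundary.

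A space is *Stein* if it is countable at infinity and, after every extension of the ground field, all coherent sheaves are acyclic. A compact Stein space is a *Liu space*. A space $X$ is *holomorphically separable* if the functions $|h|$, $h\in\mathcal O(X)$, separate points. It is *holomorphically convex* if for every compact $K$ the hull
$$\widehat K=\{x:\ |h(x)|\le \|h\|_K\text{ for all }h\in\mathcal O(X)\}$$
is compact.

A function on a good space is *PL psh* if it is locally a finite maximum $\max_i(c_i\log|f_i|+b_i)$, with $f_i$ invertible, $c_i\in\mathbb Q_{>0}$ and $b_i\in\mathbb R$. It is *psh* if it is locally the limit of a decreasing sequence of PL psh functions (compare [Wu]). A function $\psi$ is an *exhaustion* if all the sets $\{\psi<c\}$ are relatively compact.

### Previous results

In complex analysis, the Levi problem asks whether being Stein follows from local conditions. Oka solved it for domains in $\mathbb C^n$, and Docquier and Grauert for domains in Stein manifolds [Oka, DG]. Kusakabe and Ohsawa recently showed that the answer is negative in singular Stein spaces [KO].

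The known non-archimedean criteria in arbitrary dimension have a global hypothesis.

* Kiehl [Kie] proved Theorem B for spaces exhausted by affinoids with dense restriction maps.
* Liu [Liu88, Liu90] found non-affinoid compact Stein spaces, and characterized compact Stein spaces by separability and the acyclicity of $\mathcal O$. Temkin [Tem] studied the pinchings that produce such spaces. Xia [Xia] identified their algebras with the locally affinoid Banach algebras, as Temkin had conjectured.
* The strongest general criteria are those of Maculan and Poineau [MP]. A space countable at infinity is Stein if and only if it is holomorphically convex, holomorphically separable, and $\mathcal O$ is universally acyclic. They remove the last condition for spaces without boundary.

Locality fails for the G-topology, even for Liu morphisms [Xia]. Wu [Wu] has recently developed a local theory of psh functions, together with polynomial convexity in affine varieties. To my knowledge, the Levi problem was unsolved even for open subsets of $\mathbb A^2$.

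### New results

**Theorem 1 (Levi problem).** *Let $Y$ be a smooth Stein space, for example $\mathbb A^n$. Let $\Omega\subset Y$ be open and countable at infinity. The following are equivalent.*

* (a) *$\Omega$ is Stein.*
* (b) *Every point of $Y$ has an open neighbourhood $U$ such that $\Omega\cap U$ is Stein.*
* (c) *Every point of $Y$ has an open neighbourhood $U$ such that each compact subset of $\Omega\cap U$ lies in a Stein open subset of $\Omega$.*
* (d) *$\Omega$ has a psh exhaustion function.*

*In particular, the union of an increasing sequence of Stein open subsets of $Y$ is Stein.*

The last assertion is the analogue of the Behnke–Stein theorem. The next two theorems allow singularities and boundary.

**Theorem 2 (compact Levi problem).** *Let $f:X\to S$ be a morphism, with $X$ compact and $S$ holomorphically separable. If every fibre of $f$ lies in the topological interior of a Liu domain of $X$, then $X$ is Liu. In particular, every good, compact, holomorphically separable space is Liu.*

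Thus being a Liu morphism is local on the target for the Berkovich topology. Goodness cannot be omitted from the last assertion: the domain $\{|z_1|=1\}\cup\{|z_2|=1\}$ in the closed bidisc is not Stein.

**Theorem 3.** *Let $X$ be good, holomorphically separable and countable at infinity. The following are equivalent: $X$ is Stein; $X$ is holomorphically convex; $X$ has a continuous real-valued psh exhaustion function.*

This is an analogue of the Grauert–Narasimhan theorem [Nar]. It also removes the acyclicity hypothesis of [MP] for all good spaces.

For a Banach algebra $A$, let $\widetilde A$ and $\widetilde A_{\rm gr}$ denote the reduction and the graded reduction for the spectral seminorm.

**Theorem 4.** *Let $X$ be a Liu space and $A=\mathcal O(X)$.*

* (i) *$A$ is affinoid if and only if $\widetilde A_{\rm gr}$ is finitely generated over $\widetilde k_{\rm gr}$.*
* (ii) *If $X$ is strictly analytic, then $A$ is affinoid if and only if $\widetilde A$ is finitely generated over $\widetilde k$.*

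Temkin conjectured this for stable $k$ [Tem, §4.1].

### Method

The complex proof of Theorem 1 does not carry over. There is no $\bar\partial$-theory, and the boundary distance need not tend to zero at the boundary: it is constant on the open unit disc.

We first prove Theorem 2 by a contraction argument (§3) and deduce Theorem 3 (§4). In §5 we prove a division estimate whose constant does not depend on the domain. It plays the role of Skoda's theorem [Sko]. In §6 we use it to construct local psh exhaustions whose differences are bounded, and we patch them. Section 7 proves Theorem 4 and is independent of §§3–6.

## 2. Preliminaries

We use the following facts.

**(S1)** A space countable at infinity is Stein if and only if it has a G-covering by Liu domains $P_1\subset P_2\subset\cdots$ with $\mathcal O(P_{j+1})\to\mathcal O(P_j)$ of dense image. Stein spaces are holomorphically convex and separable. A space is Stein if and only if it becomes Stein over some extension of $k$ [MP, Theorem 1.11, Corollary 1.15].

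**(S2)** A space without boundary and countable at infinity is Stein if and only if it is holomorphically convex and separable. The $P_j$ can then be taken affinoid, each in the interior of the next. Global functions are dense in $\mathcal O(P_j)$, and hence $\widehat P_j=P_j$ [MP, Theorem 1.12], [Kie].

**(S3)** If $k$ is nontrivially valued, a compact strictly analytic space on which all coherent sheaves are acyclic is Liu [Liu90, Théorème 2].

**(S4)** Liu spaces are stable under closed subspaces and under fibre products over a separated space [MP, Xia]. So are Stein spaces without boundary.

In particular, a Laurent domain in a Liu space $X$ is Liu. Moreover $\mathcal O(X)$ has dense image in $\mathcal O(X\{|h|\le s\})$, because this domain is a closed subspace of the product of $X$ with a disc.

Let $X$ be Stein without boundary. A *polyhedron* of $X$ is a compact, relatively open subset of a set $\{|h_1|\le s_1,\dots,|h_m|\le s_m\}$, where $h_i\in\mathcal O(X)$ and $s_i>0$. It is affinoid by (S2).

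If $K$ is compact, every neighbourhood of $\widehat K$ contains a polyhedron that is a neighbourhood of $K$. Indeed, take a compact neighbourhood $N$ of $\widehat K$. Choose finitely many inequalities that hold strictly on $K$ and have no common solution on the topological boundary of $N$.

**Lemma 2.1.** *Let $X$ be the union of Stein open subsets $X_1\subset X_2\subset\cdots$ without boundary. Suppose that the hull in $X_{j+1}$ of every compact subset of $X_j$ lies in $X_j$. Then $X$ is Stein.*

*Proof.* Choose inductively polyhedra $P_j$ of $X_{j+1}$, contained in $X_j$, whose interiors increase to $X$. Then $P_j$ is open and closed in a Weierstrass domain of $P_{j+1}$. So (S1) applies. ∎

## 3. Gluing compact Stein spaces

The next statement is modelled on Oka's gluing lemma.

**Lemma 3.1.** *Let $X$ be compact, $h\in\mathcal O(X)$ and $0<a<b$. If $\{|h|\le b\}$ and $\{|h|\ge a\}$ are Liu, then $X$ is Liu.*

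*Proof.* By (S1) we may assume $|k^\times|=\mathbb R_{>0}$, so that all spaces are strict. Let $\mathcal F$ be a coherent sheaf. For a closed interval $I$, put $X_I=\{|h|\in I\}$ and $M_I=\mathcal F(X_I)$, a Banach space. Write $M=M_{[a,b]}$, and write $\|\cdot\|_a$, $\|\cdot\|_b$ for the norms on $M_{\{a\}}$, $M_{\{b\}}$. By Mayer–Vietoris and (S3), it suffices to prove that the sum of the restriction maps
$$\delta:M_{[0,b]}\oplus M_{[a,\infty)}\longrightarrow M$$
is surjective.

The Liu space $X_{[0,b]}$ is covered by $X_{[0,a]}$ and $X_{[a,b]}$. Hence $M_{[0,a]}\oplus M\to M_{\{a\}}$ is surjective. By the open mapping theorem, for $s\in M$ we can write $s=t+s'$ on $X_{\{a\}}$, where $t\in M_{[0,a]}$ and $s'\in M$ have norm at most $C\|s\|_a$. The sections $t$ and $s-s'$ glue. Enlarging $C$, we obtain
$$s=u+s',\qquad u\in M_{[0,b]},\quad \|u\|\le C\|s\|,\quad \|s'\|\le C\|s\|_a. \tag{1}$$
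Cutting $X_{[a,\infty)}$ at $b$ gives in the same way
$$s=v+s'',\qquad v\in M_{[a,\infty)},\quad \|v\|\le C\|s\|,\quad \|s''\|\le C\|s\|_b. \tag{2}$$
A function of modulus at most $1$ on a strict affinoid is power-bounded. So we may also assume that
$$\|h^Ns\|_a\le Ca^N\|s\|,\qquad \|h^{-N}s\|_b\le Cb^{-N}\|s\|$$
for all $N\ge0$ and $s\in M$.

Given $s\in M$, use (2) to write $h^{-N}s=v+s''$. Then use (1) to write $h^Ns''=u+s'$. This gives
$$s=\delta(u,h^Nv)+s',\qquad \|s'\|\le C^4(a/b)^N\|s\|.$$
Fix $N$ with $C^4(a/b)^N\le\frac12$. The norm of $(u,h^Nv)$ is then at most a constant times $\|s\|$. Iterating and summing shows that $\delta$ is surjective. ∎

*Proof of Theorem 2.* For $x\in X$, the set
$$\{y:\ |h(y)|=|h(x)|\text{ for all }h\in\mathcal O(X)\}$$
lies in a fibre of $f$. By compactness, finitely many inequalities $\big||h(y)|-|h(x)|\big|\le2\eta_x$, with $\eta_x>0$, already confine $y$ to a Liu domain. Cover $X$ by finitely many of the open sets defined by the corresponding inequalities with bound $<\eta_x$. We obtain $h_1,\dots,h_m\in\mathcal O(X)$ and $\eta>0$ such that every set
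$$X(I_1,\dots,I_m)=\{|h_i|\in I_i\text{ for all }i\},$$
with compact intervals $I_i\subset[0,\infty)$ of length at most $\eta$, lies in a Liu domain. Such a set is Liu by (S4).

Suppose that some $X(I_1,\dots,I_m)$ is not Liu. By Lemma 3.1, we can replace any chosen $I_i$ by either its first or its last two thirds and keep a non-Liu space. If $X$ were not Liu, repeating this would give a non-Liu set with all lengths at most $\eta$, a contradiction.

For the last assertion, take $f=\mathrm{id}$. ∎

## 4. Plurisubharmonic exhaustions

PL psh functions are stable under maxima, sums and positive rational multiples. They include $\max(\log|h|,b)$ for every analytic function $h$. We use a version of Richberg's patching argument [Ric].

**Lemma 4.1.** *Let $X$ be good and holomorphically separable, $N\subset X$ compact, and $\mathcal U$ an open covering of $N$. There are finitely many open sets $W_b$, each relatively compact in a member of $\mathcal U$, an open set $N'\supset N$, and a constant $M$ with the following property.*

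*Let $D\subset N'$ be open, $\varphi:D\to\mathbb R$ any function, and $\varepsilon\in\mathbb Q_{>0}$. Suppose that on each $D\cap W_b$ there is a PL psh function $\psi_b$ with $|\psi_b-\varphi|\le\varepsilon$. Then there is a PL psh function $\psi$ on $D$ with $|\psi-\varphi|\le M\varepsilon$.*

*Proof.* Differences of PL psh functions on $X$ are stable under maxima and minima. For $x\ne y$, there is such a difference $X\to[-1,0]$ equal to $0$ near $x$ and to $-1$ near $y$. To see this, choose $h$ with $|h(x)|\ne|h(y)|$ and take a suitable truncated affine function of $\log|h|$.

For $x\in N$, choose an open $W\ni x$ that is relatively compact in a member of $\mathcal U$. A finite minimum of the above functions gives a difference $\chi:X\to[-1,0]$ with $\chi=-1$ on the topological boundary $\partial W$, and $\chi=0$ on an open neighbourhood $W'\subset W$ of $x$.

Choose finitely many triples $(W_b,W_b',\chi_b)$ such that $N'=\bigcup W'_b$ contains $N$. Choose a PL psh function $\theta$ on $X$ such that every $\chi_b+\theta$ is PL psh. Put
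$$\psi(y)=\max_{b:\,y\in W_b}\big(\psi_b+4\varepsilon(\chi_b+\theta)\big)(y).$$
Near a point of $D\cap\partial W_b$ we have $\chi_b<-\frac12$. There the $b$-th term is smaller than a term with $\chi_{b'}=0$. Hence $\psi$ is PL psh. We may take $M=1+4\sup_{N'}|\theta|$. ∎

**Lemma 4.2.** *Let $\psi$ be PL psh on a good holomorphically separable space. Let $c<c'$, and suppose that $P'=\{\psi\le c'\}$ is compact. Then $P'$ and $P=\{\psi\le c\}$ are Liu, and $\mathcal O(P')\to\mathcal O(P)$ has dense image.*

*Proof.* Both sets are locally Weierstrass domains. So they are good, and Liu by Theorem 2. Consider
$$H=\{(x,t)\in P'\times\mathbb G_m:\ \max(\psi(x),c)\le\log|t|\le c'\}.$$
Over a small affinoid neighbourhood in $P'$, this is a Weierstrass domain in the product with an annulus. So $H$ is Liu, by Theorem 2 applied to $H\to P'$.

Therefore any $g\in\mathcal O(P)$ is a limit, on the Weierstrass domain
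$$H\{|t|\le e^c\}=P\times\{|t|=e^c\},$$
of functions $G\in\mathcal O(H)$. The constant Laurent coefficient of $G$ on $P'\times\{|t|=e^{c'}\}$ is a function $G_0\in\mathcal O(P')$. Since $H$ contains $P\times\{e^c\le|t|\le e^{c'}\}$, the restriction $G_0|_P$ is also the constant coefficient on $P\times\{|t|=e^c\}$. Hence $G_0|_P\to g$. ∎

*Proof of Theorem 3.* A Stein space is holomorphically convex by (S1).

Suppose that $X$ is holomorphically convex. Exhaust it by compact sets $K_j=\widehat K_j$ with $K_j\subset\operatorname{int}K_{j+1}$. There is a function $u_j=\max(0,\max_i(c_i\log|h_i|+b_i))$, with finitely many global $h_i$, that vanishes on $K_j$ and is at least $j$ on $K_{j+2}\setminus\operatorname{int}K_{j+1}$. Then $\sum u_j$ is a PL psh exhaustion.

Finally, let $\varphi$ be a continuous psh exhaustion. By Dini's theorem it is locally a uniform limit of PL psh functions. Lemma 4.1 gives a PL psh function $\psi_j$ near $\{\varphi\le j+3\}$ with $|\psi_j-\varphi|\le\frac14$. The sets $P_j=\{\psi_j\le j\}$ and $P'_j=\{\psi_j\le j+2\}$ are compact, and
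$$P_j\subset\operatorname{int}P_{j+1},\qquad P_{j+1}\subset P_j'.$$
By Lemma 4.2, $P_j$ is Liu and $\mathcal O(P_{j+1})$ has dense image in $\mathcal O(P_j)$. So $X$ is Stein by (S1). ∎

## 5. A uniform division estimate

In this section $L$ is a complete algebraically closed field with $|L^\times|=\mathbb R_{>0}$. Let $\mathbb T=\{|z_1|=\dots=|z_n|=1\}$, and let $B(y,r)$ be the closed polydisc of centre $y$ and radius $r$.

Call a compact domain $V\subset\mathbb T$ *locally rational* if each point of $V$ has a rational neighbourhood $U$ in $\mathbb T$ such that $U\cap V$ is a rational domain of $\mathbb T$. This property is stable under ground field extension. A polyhedron of a Stein open subset contained in $\mathbb T$ has it, because a Weierstrass domain in a rational domain is rational.

**Theorem 5.1.** *For $0<r<1$ there is a constant $C=C(L,n,r)\geq 1$ with the following property. Let $V\subset\mathbb T$ be a locally rational affinoid domain. Let $x\in\mathbb T(L)$ satisfy $\max_i|z_i-x_i|\ge r$ on $V$. Then there are $g_1,\dots,g_n\in\mathcal O(V)$ such that*
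$$\sum_i g_i\,(z_i-x_i)=1,$$
*and $|g_i(y)|\le C$ for every $y\in V(L)$ with $B(y,r)\subset V$.*

The point is that $C$ does not depend on $V$. Fix $\rho\in L$ with $|\rho|=r$.

### 5.1. Residue characteristic $p>0$

We use the adic spaces associated with our domains. Let $\pi:\mathbb T_\infty\to\mathbb T$ be the perfectoid torus, with ring $L\langle z^{\pm1/p^\infty}\rangle$. Let $\mathbb T^\flat$ be the ordinary affinoid torus over the tilt $L^\flat$. Choose pseudo-uniformizers with $L^\circ/\varpi=L^{\flat\circ}/\varpi^\flat$. We need these results of [Sch, §6].

* There is a homeomorphism $|\mathbb T_\infty|\cong|\mathbb T^\flat|$ identifying rational subsets. It induces a homeomorphism of the maximal Hausdorff quotients, which are the Berkovich spaces.
* If rational subsets $U$ and $U^\flat$ correspond, then $\mathcal O(U)$ is perfectoid and
$$\mathcal O^+(U)/\varpi=\mathcal O^+(U^\flat)^{1/p^\infty}/\varpi^\flat.$$
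* For $i>0$, the group $H^i(U,\mathcal O^+)$ is *almost zero*, that is, killed by the maximal ideal of $L^\circ$.

*Step 1: almost vanishing on $V_\infty=\pi^{-1}(V)$.* The corresponding domain $V^\flat\subset\mathbb T^\flat$ is locally rational, hence good. So it is Liu by Theorem 2.

Let $C^\bullet$ be the Čech complex of $\mathcal O^+$ for a finite covering of $V^\flat$ by rational domains of $\mathbb T^\flat$. The complex $C^\bullet[1/\varpi^\flat]$ is exact in positive degrees. By the open mapping theorem, some $(\varpi^\flat)^m$ kills $H^{>0}(C^\bullet)$. Then $(\varpi^\flat)^{m/p^e}$ kills $H^{>0}((C^\bullet)^{1/p^e})$. Hence $(C^\bullet)^{1/p^\infty}$ is almost exact in positive degrees, and so is its reduction modulo $\varpi^\flat$.

That reduction is also the reduction modulo $\varpi$ of the corresponding Čech complex of $\mathcal O^+$ on $V_\infty$. The latter complex is torsion-free and $\varpi$-adically complete. By successive approximation it is almost exact in positive degrees. Therefore $H^i(V_\infty,\mathcal O^+)$ is almost zero for $i>0$.

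*Step 2: division on $V_\infty$.* Let $\mathcal K$ be the Koszul complex of $f_i=z_i-x_i$ over $\mathcal O^+$, in degrees $-n,\dots,0$. Locally $\rho\in(f_1,\dots,f_n)\mathcal O^+$, so $\rho$ kills the cohomology sheaves of $\mathcal K$. Thus $\rho^{n+1}$ kills $\mathbb H^0(V_\infty,\mathcal K)$. By Step 1, the map
$$\mathcal O^+(V_\infty)/(f_1,\dots,f_n)\longrightarrow\mathbb H^0(V_\infty,\mathcal K)$$
has almost zero kernel. Hence $\rho^{n+2}=\sum f_iG_i$ with $G_i\in\mathcal O^+(V_\infty)$.

*Step 3: descent.* The Banach $\mathcal O(\mathbb T)$-module $\mathcal O(\mathbb T_\infty)$ has the topological basis $z^\alpha$, with $\alpha\in(\mathbb Z[1/p]\cap[0,1))^n$. Taking the coefficient of $z^0$ commutes with rational localization. It defines an $\mathcal O$-linear map $\tau:\pi_*\mathcal O\to\mathcal O$ with $\tau(1)=1$, continuous on each rational domain.

Perfectoid algebras are uniform. So on $B(1,r)$ the map $\tau$ has a finite norm $C_0$ for the supremum norms. For $y\in\mathbb T(L)$, multiplication by $y$ lifts to $\mathbb T_\infty$ and commutes with $\tau$. The norm on $B(y,r)$ is therefore also $C_0$. Take $g_i=\rho^{-n-2}\tau(G_i)$ and $C=C_0r^{-n-2}$. ∎

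### 5.2. Residue characteristic zero

We reduce to a statement about polynomials of bounded degree, and prove that statement in large characteristic. The use of Frobenius is inspired by the tight closure proof of the Briançon–Skoda theorem [HH].

Translate so that $x=0$. Then $V$ lies in the unit polydisc $\mathbb B^n$, and $\max|z_i|\ge r$ on $V$. We use the following fact [BGR, 7.3.3, 8.2.1]: a morphism of strict affinoids that is injective on rigid points and induces isomorphisms of their completed local rings is an isomorphism onto an affinoid subdomain.

*Step 1: a presentation.* We claim that
$$\mathcal O(V)=L\langle z,w_1,\dots,w_m\rangle/(P_1,\dots,P_m),$$
where the $P_j$ are polynomials and $J=\det(\partial P/\partial w)$ is invertible on $V$.

Start with any presentation $L\langle z,w\rangle/I$. Since $V$ is a domain in $\mathbb B^n$, the module $I/I^2$ is isomorphic to $\bigoplus\mathcal O(V)\,dw_j$. Lift a basis to elements $P_j\in I$. By Nakayama's lemma, $eI\subset(P)$ for some $e\in1+I$. Adding a variable $w'$ and the equation $ew'-1$ gives the required presentation, with power series in place of polynomials.

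Now $|J|$ is bounded below wherever $P$ is small. Replace $P$ by a close polynomial approximation. Hensel's lemma gives a bijection, preserving $z$, between the old and new zero sets in the unit polydisc, and the new Jacobian does not vanish on the new zero set. The claim follows from the fact above.

*Step 2: an asymptotic solution.* Let
$$E=\{(v,t)\in V\times\mathbb A^1:\ |tz_i|\le1\text{ for all }i\}.$$
The $z_i$ generate the unit ideal of $\mathcal O(V)$. So $(v,t)\mapsto(v,tz)$ is a closed immersion of $E$ in $V\times\mathbb B^n$. On $E$ we have $|\rho t|\le1$. By the open mapping theorem,
$$(\rho t)^N=\sum_\nu a_{N,\nu}(tz)^\nu,\qquad a_{N,\nu}\in\mathcal O(V),\quad\|a_{N,\nu}\|_V\le C_V,$$
with $C_V$ independent of $N$. Comparing coefficients of $t^N$ on $V\times\{|t|\le1\}$ gives $\rho^N=\sum_{|\nu|=N}a_{N,\nu}z^\nu$.

Fix $N\ge n$ with $C_V\le r^{-N}$. Approximate $\rho^{-N}a_{N,\nu}$ by polynomials $G_\nu\in L[z,w]$, and put $u=\sum_{|\nu|=N}G_\nu z^\nu$. Then on $V$,
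$$|u|=1,\qquad |G_\nu|\le|\rho|^{-2N}. \tag{3}$$

*Step 3: a first-order statement.* Let $d$ bound the degrees of the $P_j$ and $G_\nu$, and put $d'=d+N+n+md$. Keep $n,m,d,N$ fixed. Consider the following assertion about an algebraically closed, nontrivially valued field $F$.

> $(*)$ Let $\rho\in F$ with $0<|\rho|<1$. Let $P_1,\dots,P_m$ and $G_\nu$ $(|\nu|=N)$ be polynomials in $F[z,w]$ of degree at most $d$, and define $J$ and $u$ as above. Let $Z$ be the zero set of $P$ in $(F^\circ)^{n+m}$. Suppose that $z$ is injective on $Z$, and that $J\neq0$ and (3) hold on $Z$. Then there are polynomials $Q_1,\dots,Q_n$ of degree at most $d'$ such that $\sum z_iQ_i=uJ$ on $Z$, and
> $$|Q_i(\zeta)|\le|\rho|^{-3n-2}|J(\zeta)|$$
> for every $\zeta\in Z$ with $z(\zeta)+\rho(F^\circ)^n\subset z(Z)$.

For $F=L$, this proves Theorem 5.1, with $g_i=Q_i/(uJ)$ and $C=r^{-3n-2}$.

The assertion $(*)$ is a first-order sentence in the language of valued fields. The theory of algebraically closed nontrivially valued fields of residue characteristic zero is complete [Rob]. By Łoś's theorem, it therefore suffices to prove $(*)$ for one complete $F$ of each characteristic $p\ge N$.

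*Step 4: the estimate in characteristic $p$.* The hypotheses identify $Z$ with the set of $F$-points of an affinoid subdomain of $\mathbb B^n$. Put $a=\lceil np/N\rceil$, so that $a\le p$. Every monomial in $z$ of degree $aN\ge np$ is divisible by some $z_i^p$. Expanding the second factor of $u^p=u^{p-a}u^a$ gives polynomials $H_i$ with
$$u^p=\sum_i z_i^pH_i,\qquad \deg H_i\le p(d+N),$$
$$|H_i|\le|\rho|^{-2Na}\le|\rho|^{-2(n+1)p}\quad\text{on }Z.$$

The affine scheme $W=\{P=0,\ J\ne0\}$ is étale over $\mathbb A^n$. So each $H\in\mathcal O(W)$ is uniquely $\sum_{0\le\alpha_i<p}H_{(\alpha)}^pz^\alpha$. Put $\kappa(H)=H_{(0)}$. Applying $\kappa$ to the identity above gives
$$u=\sum_i z_i\,\kappa(H_i).$$
Moreover,
$$\kappa(H)^p=\prod_i\big(1-(z_i\partial_i)^{p-1}\big)H.$$
On a polydisc $B\subset z(Z)$ of radius $|\rho|$, each operator $z_i\partial_i$ has norm at most $|\rho|^{-1}$. Hence
$$\|\kappa(H_i)\|_B\le|\rho|^{-n}\|H_i\|_B^{1/p}\le|\rho|^{-3n-2}.$$

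*Step 5: the degree bound.* It remains to represent $J\kappa(H_i)$ by a polynomial of degree at most $d'$.

For étale coordinates $t$, let $\mathcal C_t(R)$ be the $p$-th root of the coefficient of $\prod t_j^{p-1}$ in the expansion of $R$ in the $p$-basis $t$. The Cartier operator $R\,dt\mapsto\mathcal C_t(R)\,dt$ on forms of top degree does not depend on the coordinates.

On $\{J\ne0\}\subset\mathbb A^{n+m}$, both $(z,w)$ and $(z,P)$ are étale coordinates, and $dz\wedge dP=J\,dz\wedge dw$. Put $R_i=H_i\,(z_1\cdots z_nP_1\cdots P_m)^{p-1}$. Then
$$J\,\mathcal C_{z,P}(R_i)=\mathcal C_{z,w}(R_iJ).$$
The left side restricts to $J\kappa(H_i)$ on $W$. The right side is a polynomial of degree at most $\deg(R_iJ)/p\le d'$. This proves $(*)$, and Theorem 5.1. ∎

## 6. Proof of Theorem 1

The main implication is (c)⇒(a). Condition (c) is stable under ground field extension. By (S1), we may therefore assume in §§6.1–6.4 that $k$ is algebraically closed and spherically complete, with $|k^\times|=\mathbb R_{>0}$.

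### 6.1. Inner parallel sets

For $A\subset\mathbb A^n$, let $A+B_r$ be the image, under addition, of the preimage of $A$ in $\mathbb A^n\times B(0,r)$. Thus $y\in x+B_r$ means that $x$ and $y$ have rational lifts at distance at most $r$ over some extension of $k$. This is an equivalence relation. For $\Omega$ open, put
$$\Omega[r]=\{x:\ x+B_r\subset\Omega\}.$$
We have $(\Omega\cap U)[r]=\Omega[r]\cap U[r]$, and $\Omega[s][r]=\Omega[r]$ for $s\le r$. Compactness of polydiscs shows that:

* $\Omega[r]$ is open, and these sets increase to $\Omega$ as $r\to0$;
* if $K\subset\Omega[r]$ is compact, then $K+B_s$ is a compact subset of $\Omega$ for some $s>r$.

The next proof is the classical Cartan–Thullen argument.

**Lemma 6.1.** *If $\Omega\subset\mathbb A^n$ is a Stein open set, then $\Omega[r]$ is Stein. The hull in $\Omega$ of each compact subset of $\Omega[r]$ lies in $\Omega[r]$.*

*Proof.* Take an affinoid exhaustion $P_j$ as in (S2), and put $s_j=r+1/j$. Writing $\partial^{[\alpha]}$ for the Hasse derivatives, let
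$$C_j=\{x\in P_j:\ |\partial^{[\alpha]}h(x)|\,s_j^{|\alpha|}\le\|h\|_{P_j}\ \text{ for all }h\in\mathcal O(\Omega)\text{ and all }\alpha\}.$$
This set is compact and equal to its hull in $\Omega$. By the Cauchy inequalities, every compact subset of $\Omega[r]$ lies in some $C_j$. By (S2), it suffices to prove that $C_j\subset\Omega[r]$.

By density, there is a closed immersion $F:P_j\to\mathbb B^m$ with components in $\mathcal O(\Omega)$. For $x\in C_j$, the Taylor series of $F$ at $x$ defines a morphism $T:B(x,r)\to\mathbb B^m$ over $\mathcal H(x)$. It agrees with $F$ near the centre. By the identity theorem, $T$ factors through the closed subspace $P_j$, and the resulting map $B(x,r)\to\mathbb A^n$ is the inclusion. Thus $x+B_r\subset P_j$. ∎

### 6.2. Bounded barriers

**Proposition 6.2.** *Let $0<r<1$. Let $D\subset\mathbb A^n$ be open and countable at infinity, with $D\subset\mathbb T$ and $D[r]=D$. Suppose that each compact subset of $D$ lies in a Stein open subset of $D$.*

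*Then for every compact $K\subset D$ and every $\eta>0$, there is a PL psh function $u:D\to[0,1+\eta]$ with $u=0$ on $K$ and $u\ge1$ outside a compact subset of $D$.*

*Proof.* Fix $x\in\overline D\setminus D$. We construct a PL psh function $u_x:D\to[0,1+\eta]$ that vanishes on $K$ and is at least $1$ near $x$. Since $\overline D\setminus D$ is compact, a finite maximum of such functions proves the proposition.

Consider affinoid domains $U\subset D$ with a closed immersion $F:U\to\mathbb B^m$, and subdomains $U'=\{|F|\le\theta\}$ with $0<\theta<1$. Since $D$ has no boundary, the interiors of such sets $U'$ cover $D$ [Ber90, §2.5]. Fix countably many whose interiors cover $D$, and call them *charts*. Enlarge $K$ to a finite union of charts.

*Step 1: a bounded solution on all of $D$.* Let $L$ be the completed algebraic closure of $\mathcal H(x)$, and put $x_i=z_i(x)$. Since $D[r]=D$ and $x\notin D$, we have $\max|z_i-x_i|>r$ on $D_L$.

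Choose polyhedra $V_j$ of Stein open subsets of $D$ such that every compact subset of $D$ lies in $V_j$ for large $j$. Theorem 5.1 gives functions $g_i^{(j)}\in\mathcal O((V_j)_L)$ with $\sum g_i^{(j)}(z_i-x_i)=1$. For each chart and large $j$ we have $U+B_r\subset V_j$, so $\|g_i^{(j)}\|_{U_L}\le C$. Here $C$ depends only on $L,n,r$.

Let $E=\ell^\infty(L)/c_0(L)$, with the norm $\limsup$. For $y\in D(k)$, let $G_i(y)\in E$ be the class of the sequence $(g_i^{(j)}(y))_j$, which is defined for large $j$. Then
$$\|G_i(y)\|\le C,\qquad \sum_i G_i(y)(y_i-x_i)=1.$$
On each $U_L$, the open mapping theorem lets us write the $g_i^{(j)}$ as power series in $F$ with coefficients bounded independently of $j$. Hence on $U'(k)$,
$$G_i=\sum_\nu a_{i,\nu}F^\nu,\qquad a_{i,\nu}\in E,\quad\sup_\nu\|a_{i,\nu}\|<\infty. \tag{4}$$

Let $E_0$ be the closed $\mathcal H(x)$-linear span of $1$ and of all these coefficients, over all charts. It is a Banach space of countable type. The Hahn–Banach theorem for such spaces [vR, Theorem 3.16] gives an $\mathcal H(x)$-linear form $\lambda:E_0\to\mathcal H(x)$ with $\lambda(1)=1$ and $\|\lambda\|\le2$. The maps $g_i=\lambda\circ G_i:D(k)\to\mathcal H(x)$ have expansions of the form (4), and
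$$|g_i(y)|\le2C,\qquad \sum_i g_i(y)(y_i-x_i)=1.$$

*Step 2: truncation.* Let $\varepsilon>0$. Let $R$ be the ring of rational functions on $\mathbb A^n$ that are regular at $x$. Its image in $\mathcal H(x)$ is dense. By (4), this image contains a finite-dimensional $k$-subspace $E_1$ such that each $g_i(y)$, $y\in K(k)$, is within $\varepsilon$ of $E_1$.

Since $k$ is spherically complete with full value group, finite-dimensional normed $k$-spaces have orthonormal bases. Ingleton's Hahn–Banach theorem then gives a $k$-linear projection $\Pi:\mathcal H(x)\to E_1$ of norm at most $1$ [vR]. Using a basis of $E_1$, write
$$\Pi g_i(y)=\sum_l\gamma_{il}(y)\,c_l(x),\qquad c_l\in R.$$
By (4), each $\gamma_{il}$ is given by an analytic function on each chart. These functions agree at the $k$-points of overlaps, so they glue. Thus $\gamma_{il}$ belongs to the ring $\mathcal O^b(D)$ of bounded analytic functions. Put
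$$\Phi=1-\sum_{i,l}(\gamma_{il}\otimes c_l)(z_i\otimes1-1\otimes z_i)\ \in\ \mathcal O^b(D)\otimes_kR.$$
For $y\in D(k)$, its value at $(y,x)$ is $\sum_i(g_i-\Pi g_i)(y)\,(y_i-x_i)$. This has absolute value at most $2C$, and at most $\varepsilon$ if $y\in K(k)$.

*Step 3: restriction to the diagonal.* Write $\Phi=\sum_{l=1}^th_l\otimes b_l$, where $b_1(x),\dots,b_s(x)$ are orthonormal over $k$ and $b_l(x)=0$ for $l>s$. Put $H=\max_{l\le s}|h_l|$. Step 2 and the density of $k$-points give
$$H\le2C\ \text{ on }D,\qquad H\le\varepsilon\ \text{ on }K.$$

Choose a neighbourhood $W_x$ of $x$ on which all $b_l$ are regular, $|b_l|\le2$ for $l\le s$, and $|b_l|\cdot\|h_l\|_D<1$ for $l>s$. By its definition, $\Phi$ equals $1$ on the diagonal. So $\sum h_lb_l=1$ on $D\cap W_x$, and therefore $H\ge\frac12$ there.

Finally, choose an integer $N\ge1$ with $\log(4C)\le N\eta$, and take $\varepsilon=e^{-N}/2$. The function
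$$u_x=\max\Big(0,\ 1+\frac1N\log(2H)\Big)$$
has the required properties. ∎

### 6.3. Bounded open subsets of $\mathbb A^n$

Let $\Omega$ be bounded and satisfy (c). After an affine change of coordinates, $\overline\Omega\subset\mathbb T$. Cover $\overline\Omega$ by finitely many Stein open sets $U_a$ as in (c). By (S4), each compact subset of $\Omega\cap U_a$ lies in a Stein open subset of $\Omega\cap U_a$.

Take $r<1$ so small that the sets $U_a[r]$ still cover $\overline\Omega$. Put
$$D=\Omega[r],\qquad D_a=(\Omega\cap U_a)[r]=D\cap U_a[r].$$
There is a countable family of Stein open sets $S\subset\Omega\cap U_a$ such that each compact subset of $\Omega\cap U_a$ lies in one of them. Each compact subset of $D_a$ then lies in some $S[r]$, which is Stein by Lemma 6.1. So $D_a$ and $D$ are countable at infinity, and Proposition 6.2 applies to $D_a$.

We now build local exhaustions with bounded differences, an idea that goes back to Kerzman and Rosay [KR]. Apply Lemma 4.1 in $\mathbb A^n$ to $N=\overline\Omega$ and the covering $(U_a[r])$. We obtain finitely many open sets $W_b$, with $W_b$ relatively compact in $U_{a(b)}[r]$.

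Construct compact sets $\emptyset=K_0\subset K_1\subset\cdots$ exhausting $D$, each in the interior of the next, as follows. Given $K_j$ with $j\ge1$, Proposition 6.2 provides PL psh functions
$$u_{b,j}:D_{a(b)}\longrightarrow[0,1+2^{-j}]$$
that vanish on $K_j\cap\overline W_b$ and are at least $1$ outside a compact set. Choose $K_{j+1}$ so large that $u_{b,j}\ge1$ on $D_{a(b)}\setminus K_{j+1}$ for all $b$.

The sum $\psi_b=\sum_{j\ge1}u_{b,j}$ is locally finite on $D\cap W_b$, so it is PL psh there. At a point of $W_b\cap(K_{j+1}\setminus K_j)$, the terms of index greater than $j$ vanish, and those of index less than $j$ are at least $1$. At such a point,
$$j-1\le\psi_b\le j+1.$$

Let $\varphi$ equal $j$ on $K_{j+1}\setminus K_j$. Lemma 4.1 gives a PL psh function on $D$ at bounded distance from $\varphi$. It is an exhaustion, so $D$ is Stein by Theorem 3.

Thus $\Omega[r]$ is Stein for all small $r$. Since $\Omega[r]=\Omega[s][r]$ for $s<r$, Lemmas 6.1 and 2.1 show that $\Omega$ is Stein.

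### 6.4. The general case of (c)⇒(a)

We follow the retraction method of [DG]. We may assume that $Y$ is connected. By Lütkebohmert's embedding theorem [Lüt], a Stein space without boundary and of bounded embedding dimension is a closed subspace of some $\mathbb A^N$. Fix such an embedding of $Y$. By Lemma 2.1, it suffices to show that $\Omega\cap\{\|y\|<j\}$ is Stein for each $j$.

By Theorem B, the tangent bundle of $Y$ has a complement in the trivial bundle of rank $N$. Let $E\subset Y\times\mathbb A^N$ be its total space, and $\pi:E\to Y$ the projection. The map
$$e:E\to\mathbb A^N,\qquad (y,v)\mapsto y+v,$$
is étale along the zero section and induces isomorphisms of completed residue fields there. So it is a local isomorphism along the zero section [Ber93, Theorem 3.4.1].

The map $e$ is injective on the compact set $\{\|y\|\le j,\ v=0\}$. It is therefore an open immersion on an open neighbourhood $E'$ of that set. Identify $E'$ with its image in $\mathbb A^N$. For small $\delta>0$, the Stein open set
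$$T=\{(y,v)\in E:\ \|y\|<j,\ \|v\|<\delta\}$$
is relatively compact in $E'$.

The set $\Omega'=T\cap\pi^{-1}(\Omega)$ is bounded and countable at infinity. It satisfies (c) in $\mathbb A^N$. This is trivial at points outside $\overline T$. At points of $E'$ it follows from (c) for $\Omega$, because $T\cap\pi^{-1}(S)$ is Stein for every Stein open $S\subset\Omega$, by (S4).

By §6.3, $\Omega'$ is Stein. So is its closed subspace $\Omega\cap\{\|y\|<j\}$.

### 6.5. The remaining implications

Let $k$ again be arbitrary. The implications (a)⇒(b)⇒(c) are trivial, and (a)⇒(d) follows from Theorem 3.

Assume (d). Let $\psi$ be a psh exhaustion of $\Omega$, and put $G=\{\psi<c\}$. Each point of the compact set $\overline G\subset\Omega$ has a Stein open neighbourhood $U$ on which $\psi$ is a decreasing limit of PL psh functions $\psi_j$. Then $G\cap U$ is the increasing union of the sets $\{\psi_j<c\}$.

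Each of these sets is Stein by Theorem 3. Indeed, if $\varphi$ is a PL psh exhaustion of $U$, then
$$\max\Big(\varphi,\ \sum_{m\ge1}\max\big(0,\,1+m(\psi_j-c)\big)\Big)$$
is a PL psh exhaustion of $\{\psi_j<c\}$.

So $G$ is countable at infinity and satisfies (c). Hence $G$ is Stein. Every compact subset of $\Omega$ lies in such a $G$, so $\Omega$ satisfies (c). This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 4

We begin with an observation. Suppose that $X$ is strict and $\widetilde A_{\rm gr}$ is finitely generated. Then $\widetilde A$ is finitely generated. Indeed, the degrees of homogeneous generators are torsion modulo $|k^\times|$, so finitely many normalized monomials in them generate the part of degree $1$.

The graded reduction of an affinoid algebra is finitely generated [Tem04, Proposition 3.1]. With the observation, this gives both "only if" assertions. We now prove the converses.

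*Step 1: a strict space over a nontrivially valued field.* In case (i), choose a polyradius $r$, multiplicatively independent over $\sqrt{|k^\times|}$, such that the corresponding field $K_r$ of Laurent series is nontrivially valued and $X_{K_r}$ is strict. The spectral seminorm of $\sum a_\nu t^\nu\in A\widehat\otimes K_r$ is $\max\|a_\nu\|_Xr^\nu$. So the graded reduction of this algebra is generated by $\widetilde A_{\rm gr}$ and the $\tilde t_i^{\pm1}$. By the observation, its ordinary reduction is finitely generated.

In case (ii) with $k$ trivially valued, $\widetilde A=\widetilde A_{\rm gr}$, and the same reduction applies.

Temkin's descent lemma [Tem, §2.4] says that a Banach algebra is affinoid if it becomes affinoid over $K_r$, or over the completed algebraic closure of $K_r$. We may thus assume that $k$ is nontrivially valued, $X$ is strict, and $\widetilde A$ is finitely generated. It suffices to show that $A_K=\mathcal O(X_K)$ is affinoid, where $K$ is the completed algebraic closure of $k$.

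*Step 2: the reduction of $A_K$ is finitely generated.* Every element of $A_K^\circ$ can be approximated by some $g\in A\otimes_kl$, with $l/k$ finite Galois. The polynomial $\prod_\sigma(T-\sigma g)$ has coefficients in $A^\circ$. Hence $\widetilde{A_K}$ is integral over the finitely generated $\widetilde K$-subalgebra $R$ generated by $\widetilde A$.

Let $A'=\mathcal O((X_K)_{\rm red})$. Since $X_K$ is Liu, $A_K\to A'$ is surjective, and the two algebras have the same reduction. Let $B$ be the product of the algebras of a finite strictly affinoid covering of $(X_K)_{\rm red}$. Then $A'\subset B$ is closed, and the inclusion is isometric for the supremum norms. So $\widetilde{A'}\subset\widetilde B$.

The algebra $\widetilde B$ is reduced and finitely generated, so it embeds in a finite product of finitely generated field extensions of $\widetilde K$. By Noether's finiteness theorem, the integral closure of $R$ in that product is finite over $R$. Thus $\widetilde{A'}$ is finitely generated.

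*Step 3: $A'$ is affinoid.* Lift generators of $\widetilde{A'}$ to $f_1,\dots,f_m\in A'^\circ$. By [BGR, 6.4.3], there is a surjection
$$\alpha:K\langle T_1,\dots,T_n\rangle\longrightarrow B$$
that maps the unit ball onto $B^\circ$. Adding variables, we may assume $\alpha(T_i)=f_i$ for $i\le m$. Choose $g_1,\dots,g_s\in\ker\alpha$ of norm at most $1$ whose reductions generate $\ker\tilde\alpha$.

Choose three families in $K^\circ\langle T\rangle$ whose reductions together form a basis of $\widetilde K[T]$:

1. elements $T^\nu g_j$ whose reductions form a basis of $\ker\tilde\alpha$;
2. monomials in $T_1,\dots,T_m$ whose images form a basis of $\widetilde{A'}$;
3. further monomials.

All their coefficients lie in the subring generated by the coefficients of the $g_j$. A subring of $K^\circ$ generated by a null sequence is *bald*: its absolute values less than $1$ are bounded away from $1$. Bosch's lifting theorem says that a family with coefficients in a bald ring, whose reduction is a basis, is an orthonormal Schauder basis [Bos, §2.3]. So our three families form such a basis of $K\langle T\rangle$.

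Every $a\in A'$ is therefore $a_2+a_3$. Here $a_2\in\alpha(K\langle T_1,\dots,T_m\rangle)\subset A'$, and $a_3$ is a convergent combination of the images of the third family. These images are orthonormal, and the span of their reductions meets $\widetilde{A'}$ only in $0$. Since $a_3\in A'$, normalizing and reducing shows that $a_3=0$. Thus $K\langle T_1,\dots,T_m\rangle\to A'$ is surjective.

*Step 4: nilpotents.* The ring $A_K$ is noetherian [MP, Proposition 2.6]. So the kernel $I$ of $A_K\to A'$ is a finitely generated nilpotent ideal. Lifts of the $f_i$ and generators of $I$ are power-bounded, and they define a morphism from a Tate algebra to $A_K$. By Step 3 and induction, it is surjective modulo each power of $I$. Hence it is surjective, and $A_K$ is affinoid. ∎

## References

[Ber90] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.

[Ber93] V. Berkovich, Étale cohomology for non-Archimedean analytic spaces, Publ. Math. IHÉS 78 (1993).

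[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[Bos] S. Bosch, *Lectures on formal and rigid geometry*, Lecture Notes in Math. 2105, 2014.

[DG] F. Docquier, H. Grauert, Levisches Problem und Rungescher Satz für Teilgebiete Steinscher Mannigfaltigkeiten, Math. Ann. 140 (1960).

[HH] M. Hochster, C. Huneke, Tight closure, invariant theory, and the Briançon–Skoda theorem, J. Amer. Math. Soc. 3 (1990).

[Kie] R. Kiehl, Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie, Invent. Math. 2 (1967).

[KO] Y. Kusakabe, T. Ohsawa, Holomorphic interpolation and the Levi problem, arXiv:2611.10807.

[KR] N. Kerzman, J.-P. Rosay, Fonctions plurisousharmoniques d'exhaustion bornées et domaines taut, Math. Ann. 257 (1981).

[Liu88] Q. Liu, Un contre-exemple au « critère cohomologique d'affinoïdité », C. R. Acad. Sci. Paris 307 (1988).

[Liu90] Q. Liu, Sur les espaces de Stein quasi-compacts en géométrie rigide, Tôhoku Math. J. 42 (1990).

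[Lüt] W. Lütkebohmert, *Steinsche Räume in der nichtarchimedischen Funktionentheorie*, Schriftenreihe Math. Inst. Univ. Münster (2) 6, 1973.

[MP] M. Maculan, J. Poineau, Notions of Stein spaces in non-Archimedean geometry, J. Algebraic Geom. 30 (2021), 287–330.

[Nar] R. Narasimhan, The Levi problem for complex spaces II, Math. Ann. 146 (1962).

[Oka] K. Oka, Sur les fonctions analytiques de plusieurs variables IX, Japan. J. Math. 23 (1953).

[Ric] R. Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. 175 (1968).

[Rob] A. Robinson, *Complete theories*, North-Holland, 1956.

[Sch] P. Scholze, Perfectoid spaces, Publ. Math. IHÉS 116 (2012).

[Sko] H. Skoda, Application des techniques $L^2$ à la théorie des idéaux d'une algèbre de fonctions holomorphes avec poids, Ann. Sci. ÉNS 5 (1972).

[Tem04] M. Temkin, On local properties of non-Archimedean analytic spaces II, Israel J. Math. 140 (2004).

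[Tem] M. Temkin, Non-archimedean pinchings, arXiv, May 2021.

[vR] A. C. M. van Rooij, *Non-Archimedean functional analysis*, Marcel Dekker, 1978.

[Wu] L. Wu, On the local theory of non-archimedean psh functions, arXiv:2609.27610.

[Xia] M. Xia, On Liu morphisms in non-Archimedean geometry, arXiv:2106.08032.
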